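\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Bplus}{\mathbf{B}_{+}}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{Base points of adjoint bundles via global subadditivity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $H$ be a very ample line bundle on a smooth projective variety $X$ of dimension $n$. In this note we show that for every integer $a>n/2$ the adjoint bundle $K_X+aH$ is globally generated as soon as it is nef, and has a nonzero section as soon as it is pseudoeffective. Both facts come from a formula for base loci (cf.\ Theorem \ref{main}): if $L$ is any line bundle such that $L-K_X-\frac n2H$ is nef and big, then
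$$\Bs|L|=\Bplus(L+H),$$
where $\Bplus$ denotes the augmented base locus. The coefficient $n/2$ in this formula is optimal in every dimension. In \S4 we also prove that $K_X+aH$ is very ample as soon as it is ample when $a\ge n/2+1$, and that a smooth variety of Castelnuovo--Mumford regularity at most $(n+1)/2$ is covered by lines.

Deciding when a nef adjoint bundle is globally generated is a basic problem of adjunction theory. For $a\ge n+1$ global generation follows from Kodaira vanishing and regularity, and for $a=n-1$ it is the theorem of Sommese and Van de Ven \cite{svdv}. For $a=n-2$ there is a three-dimensional counterexample, and the known general result is that \emph{twice} a nef and big $K_X+(n-2)H$ is globally generated; see \cite{bs} Chapter 13, and \cite{sommese} for a survey of results and open problems on this system. Our theorem settles the case $a=n-2$ for all $n\ge5$, and the case $a=n-k$ for all $n>2k$. For ample $H$, Andreatta and Wi\'sniewski \cite{aw} proved global generation relative to the adjoint contraction, when its fibers have small dimension.

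That a nef $K_X+aH$ should at least have a section is a case of the effective non-vanishing conjecture of Ionescu, Ambro and Kawamata (cf.\ \cite{ambro}, \cite{kawamata}). The pseudoeffective version was raised by Andreatta and Fontanari \cite{af}. For very ample $H$, hyperplane sections reduce the nef case to dimension $n-a+1$, so H\"oring's theorem on threefolds \cite{horing} applies when $a\ge n-2$. The general results known to us all require $n-a$ to be small in this way. For toric manifolds, on the other hand, Dickenstein and Nill \cite{dn} reached half the dimension by combinatorial methods. We obtain non-vanishing in their range on every projective manifold. Our argument needs $H$ to be very ample, and we make no claim about arbitrary ample line bundles.

The tool, proved in \S3, is a global form of the subadditivity theorem of Demailly, Ein and Lazarsfeld \cite{del} (Theorem \ref{subadditivity}). It writes the sections of $L_1+L_2$ as sums of products of sections of $L_1+jH$ and $L_2-jH$. With $j=0$ alone, the theorem of Bertram, Ein and Lazarsfeld \cite{bel} asks for $n+1$ copies of $H$ in each $L_i-K_X$. When $j$ is allowed to vary, $n+1$ copies in total are enough, and this is where the factor $1/2$ comes from. We borrow restriction to the diagonal from \cite{del}, vanishing on a blow-up from \cite{bel}, and the classical device of making the diagonal a linear section of the ruled join, as in Deligne's proof of the connectedness theorem (cf.\ \cite{fl}).

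\section{Preliminaries}

\noindent
{\bf Notation.}
We work over $\CC$ and write line bundles additively. Throughout, $X$ is a smooth irreducible projective variety of dimension $n\ge1$, embedded in $\PP(V)$ by a very ample line bundle $H$, with $V=H^0(X,H)$. Projective bundles parametrize one-dimensional quotients. Lines in $X$ are lines for this embedding, and $X$ is \emph{secant defective} if its secant variety has dimension less than $2n+1$.

To treat a borderline case together with the main one, we call a $\QQ$-divisor $P$ on $X$ \emph{admissible} if one of the following holds:
\begin{itemize}
\item $P$ is nef and big, or
\item $P$ is nef and $X$ is not secant defective.
\end{itemize}
The sum of an admissible and a nef $\QQ$-divisor is admissible.

Base loci are regarded as sets. The augmented base locus $\Bplus(D)$ is the intersection of the sets $\Supp(B)$ over all decompositions $D\sim_{\QQ}A+B$ into $\QQ$-divisors with $A$ ample and $B$ effective. It is empty if and only if $D$ is ample, and different from $X$ if and only if $D$ is big.

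\medskip
\noindent
{\bf Multiplier ideals.}
For an effective $\QQ$-divisor $B$ on a smooth variety $Y$ we write $\JJ(Y,B)$, or $\JJ(B)$, for the multiplier ideal. We use the following properties (\cite{positivity} 9.2.33, 9.5.45, 9.5.22 and 9.4.26).
\begin{enumerate}
\item[(M1)] If $f:Y'\to Y$ is proper and birational, with $Y'$ smooth, then
$$\JJ(Y,B)=f_*\big(\OO_{Y'}(K_{Y'/Y})\otimes\JJ(Y',f^*B)\big).$$
\item[(M2)] If $f:Y'\to Y$ is smooth, then $\JJ(Y',f^*B)=\JJ(Y,B)\cdot\OO_{Y'}$.
\item[(M3)] On a product, $\JJ(Y_1\times Y_2,p_1^*B_1+p_2^*B_2)=\JJ(Y_1,B_1)\boxtimes\JJ(Y_2,B_2)$.
\item[(M4)] If $N$ is a line bundle on $X$ and $N-K_X-B-nH$ is ample, then $N\otimes\JJ(X,B)$ is globally generated.
\end{enumerate}
The next extension statement is a well-known companion of the restriction theorem (cf.\ \cite{positivity} 9.5.1). We include the proof.

\begin{lemma}\label{extension}
Let $E$ be a smooth irreducible divisor on a smooth projective variety $Y$, and $\Gamma$ an effective $\QQ$-divisor whose support does not contain $E$. Let $N$ be a line bundle such that $N-K_Y-E-\Gamma$ is nef and big. Then every section of $N_{|E}\otimes\JJ(E,\Gamma_{|E})$ is the restriction of a section of $N\otimes\JJ(Y,\Gamma)$.
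\end{lemma}
\begin{proof}
Let $f:Y'\to Y$ be a log-resolution of $(Y,E+\Gamma)$, let $E'$ be the proper transform of $E$, and let $g:E'\to E$ be the induced map. Set
$$N'=K_{Y'}+f^*(N-K_Y-E)-\lfloor f^*\Gamma\rfloor.$$
Kawamata--Viehweg vanishing gives $H^1(Y',N')=0$, so every section of $(N'+E')_{|E'}$ extends to $Y'$. The divisor $E'$ is not a component of $f^*\Gamma$ and has normal crossings with it. Therefore
$$(N'+E')_{|E'}=g^*(N_{|E})+K_{E'/E}-\lfloor g^*(\Gamma_{|E})\rfloor,$$
and the sections of this line bundle are those of $N_{|E}\otimes\JJ(E,\Gamma_{|E})$. On the other hand
$$N'+E'=f^*N+K_{Y'/Y}-\lfloor f^*\Gamma\rfloor-(f^*E-E'),$$
with $f^*E-E'$ effective, so the sections of $N'+E'$ are among those of $N\otimes\JJ(Y,\Gamma)$. These identifications commute with restriction, as one sees at the generic point of $E$, over which $f$ is an isomorphism.
\end{proof}

\noindent
{\bf The ruled join.}
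Let $p_1,p_2$ be the projections of $X\times X$, and consider the $\PP^1$-bundle
$$q:T=\PP(p_1^*H\oplus p_2^*H)\longrightarrow X\times X,$$
with tautological line bundle $\xi$. Put $q_i=p_i\circ q$. The quotient map $q_1^*H\oplus q_2^*H\to\xi$ has components $u_i:q_i^*H\to\xi$. They vanish along disjoint sections $D_1,D_2$ of $q$, and
\begin{equation}\label{classes}
\xi\sim q_i^*H+D_i,\qquad K_T\sim q_1^*K_X+q_2^*K_X-D_1-D_2.
\end{equation}
On $T^\circ=T\setminus(D_1\cup D_2)$ we have the isomorphism $\lambda=u_2^{-1}u_1:q_1^*H\to q_2^*H$. As a rational section of $q_2^*H-q_1^*H$ it has divisor $D_1-D_2$. Each $v\in V$ gives a section
$$\sigma(v)=u_1(q_1^*v)-u_2(q_2^*v)\in H^0(T,\xi),$$
and we let $Z\subset T$ be the common zero scheme of all the $\sigma(v)$.

\begin{lemma}\label{join}
With this notation:

\noindent
(1) $Z$ lies in $T^\circ$, the map $q$ sends it isomorphically onto the diagonal, and $\lambda_{|Z}$ is the identity of $H$. In particular $Z\cong X$ is smooth of codimension $n+1$ in $T$.

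\noindent
(2) Let $b:Y\to T$ be the blow-up along $Z$, with exceptional divisor $E$. Then $G=b^*\xi-E$ is globally generated.

\noindent
(3) If $P_1$ and $P_2$ are admissible, then $b^*(q_1^*P_1+q_2^*P_2)+(n+1)G$ is nef and big.
\end{lemma}
\begin{proof}
Along $D_1$ the map $u_1$ vanishes and $u_2$ is invertible. Since $V$ generates $H$, the $\sigma(v)$ have no common zero there, and the same holds for $D_2$. Now $T^\circ$ represents the functor of triples $(x_1,x_2,\lambda)$, with $x_i:S\to X$ morphisms of schemes and $\lambda:x_1^*H\to x_2^*H$ an isomorphism. Such a triple lies in $Z$ exactly when $\lambda$ identifies the two quotients $V\otimes\OO_S\to x_i^*H$. As $X\to\PP(V)$ is a closed embedding, this means that $x_1=x_2$ and that $\lambda$ is the identity. This proves (1). Part (2) holds because $Z$ is cut out as a scheme by sections of $\xi$.

The divisor in (3) is nef by (2). For distinct points $x_1,x_2\in X$, the fiber of $q$ over $(x_1,x_2)$ misses $Z$, and the $\sigma(v)$ map it isomorphically onto the line through $x_1$ and $x_2$. So the morphism $Y\to\PP(V)$ that they define has the secant variety as its image. If $X$ is not secant defective, then $G$ is big and we are done. Otherwise $P=p_1^*P_1+p_2^*P_2$ is nef and big on $X\times X$. Since $G$ has degree one on the general fiber of $q\circ b$, we get
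$$\big(b^*q^*P+(n+1)G\big)^{2n+1}\ \ge\ (b^*q^*P)^{2n}\cdot G\ =\ P^{2n}\ >\ 0,$$
so the divisor is big in this case too.
\end{proof}

\section{Global subadditivity for adjoint bundles}

This section contains the multiplication statement on which the rest of the paper depends. Its local model is the inclusion $\JJ(B_1+B_2)\subseteq\JJ(B_1)\cdot\JJ(B_2)$ of \cite{del}. The case $B_1=B_2=0$ suffices for the results on global generation, while the multiplier ideals are needed for non-vanishing and for the description of base loci.

\begin{theorem}\label{subadditivity}
For $i=1,2$, let $L_i$ be a line bundle and $B_i$ an effective $\QQ$-divisor on $X$, and let $t_i\in\QQ$. Assume that:
\begin{itemize}
\item $t_1+t_2=n+1$ and
\item $L_i-K_X-B_i-t_iH$ is admissible for $i=1,2$.
\end{itemize}
Then every section of $(L_1+L_2)\otimes\JJ(B_1+B_2)$ is a sum of products $s_1s_2$, with
$$s_1\in H^0\big(X,(L_1+jH)\otimes\JJ(B_1)\big),\qquad s_2\in H^0\big(X,(L_2-jH)\otimes\JJ(B_2)\big),$$
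where $j$ ranges over the integers with $-t_1<j<t_2$.
\end{theorem}
\begin{proof}
We extend the section from $Z\cong X$ to the join $T$, and then expand the extension in powers of $\lambda$. Write $P_i=L_i-K_X-B_i-t_iH$ and $c_i=\lceil t_i\rceil-1$. On $T$ consider the line bundle and the effective $\QQ$-divisor
$$M=\sum_{i=1}^2\big(q_i^*L_i+c_iD_i\big),\qquad
\Delta=\sum_{i=1}^2\big(q_i^*B_i+(\lceil t_i\rceil-t_i)D_i\big).$$
By (\ref{classes}) we have
$$M-K_T-\Delta\ \sim_{\QQ}\ \sum_{i=1}^2\big(q_i^*P_i+t_i(q_i^*H+D_i)\big)\ \sim_{\QQ}\ q_1^*P_1+q_2^*P_2+(n+1)\xi.$$
Since $Z$ has codimension $n+1$, on the blow-up $K_Y=b^*K_T+nE$. Hence
\begin{equation}\label{positive}
b^*M-K_Y-E-b^*\Delta\ \sim_{\QQ}\ b^*(q_1^*P_1+q_2^*P_2)+(n+1)G,
\end{equation}
which is nef and big by Lemma \ref{join}(3).

By Lemma \ref{join}(1), $Z$ is not contained in $\Supp(\Delta)$, and under the identification $Z\cong X$ we have
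$$M_{|Z}=L_1+L_2,\qquad \Delta_{|Z}=B_1+B_2.$$
Let $s$ be a section of $(L_1+L_2)\otimes\JJ(B_1+B_2)$. The map $E\to Z$ is a projective bundle, so by (M2) the pullback of $s$ to $E$ is a section of $(b^*M)_{|E}\otimes\JJ(E,(b^*\Delta)_{|E})$. By (\ref{positive}) and Lemma \ref{extension}, it extends to a section of $b^*M\otimes\JJ(Y,b^*\Delta)$. As $K_{Y/T}$ is effective, (M1) gives $b_*\JJ(Y,b^*\Delta)\subseteq\JJ(T,\Delta)$. We thus obtain
$$\tilde s\in H^0\big(T,M\otimes\JJ(T,\Delta)\big)\quad\text{with}\quad\tilde s_{|Z}=s.$$

The open set $T^\circ$ is a $\CC^*$-bundle over $X\times X$, and
\begin{equation}\label{grading}
q_*\OO_{T^\circ}=\bigoplus_{j\in\ZZ}\big(\OO_X(jH)\boxtimes\OO_X(-jH)\big)\cdot\lambda^j.
\end{equation}
On $T^\circ$ we can therefore write $\tilde s$ uniquely as a finite sum
$$\tilde s=\sum_jf_j\lambda^j,\qquad f_j\in H^0\big(X\times X,(L_1+jH)\boxtimes(L_2-jH)\big).$$
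As a rational section of $q_1^*L_1+q_2^*L_2$, this sum has order at least $-c_i$ along $D_i$. Since $\lambda$ has divisor $D_1-D_2$, it follows that $f_j=0$ unless $-c_1\le j\le c_2$, that is, unless $-t_1<j<t_2$.

By (M2) and (M3), the ideal $\JJ(T,\Delta)$ is generated on $T^\circ$ by $\JJ(B_1)\boxtimes\JJ(B_2)$. It is therefore homogeneous for the grading (\ref{grading}), and each $f_j$ vanishes along $\JJ(B_1)\boxtimes\JJ(B_2)$. The K\"unneth formula gives
$$f_j\in H^0\big(X,(L_1+jH)\otimes\JJ(B_1)\big)\otimes H^0\big(X,(L_2-jH)\otimes\JJ(B_2)\big).$$
Finally $\lambda$ is the identity on $Z$, so $s$ is the sum of the restrictions of the $f_j$ to the diagonal. This is the required expression.
\end{proof}

If no twist by a negative multiple of $H$ has sections, only $j=0$ contributes, and we get ordinary surjectivity of multiplication maps.

\begin{corollary}\label{ring}
Let $L$ be a line bundle on $X$ which is nef but not big, and assume that $L-K_X-\frac{n+1}2H$ is admissible. Then the ring $\bigoplus_{m\ge0}H^0(X,mL)$ is generated in degree one.
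\end{corollary}
\begin{proof}
For $m\ge1$, apply Theorem \ref{subadditivity} with $L_1=L$, $L_2=mL$, $B_i=0$ and $t_i=(n+1)/2$. Since $L$ is not big, neither $L-jH$ nor $mL-jH$ has a nonzero section when $j>0$. Hence $H^0(L)\otimes H^0(mL)\to H^0((m+1)L)$ is surjective.
\end{proof}

For instance, let $\EE$ be a very ample vector bundle of rank $r$ on a smooth projective variety $S$, with $r>\dim S\ge1$. Then $K_S+\det\EE$ is nef by the cone theorem, since $\det\EE$ has degree at least $r$ on every rational curve. Its pullback to $X=\PP(\EE)$ is $K_X+rH$, with $H$ the tautological bundle, and $r>(n+1)/2$. So the section ring of $K_S+\det\EE$ is generated in degree one.

\section{Sommese--Van de Ven-type base point free theorem}

Theorem \ref{subadditivity} lets us pass from sections of $2L+H$ to sections of $L$: of the two line bundles $L+jH$ and $L+(1-j)H$, one is always a nonpositive twist of $L$. Replacing $L$ by $2L+H$ doubles $L+H$, so repeating this step connects $L$ with the large multiples of $L+H$.

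\begin{theorem}\label{main}
Let $X$ be a smooth projective variety of dimension $n$, and $H$ a very ample line bundle on $X$. Let $L$ be a line bundle such that $L-K_X-\frac n2H$ is admissible, for example nef and big. Then
$$\Bs|L|=\Bplus(L+H).$$
In particular, $L$ is globally generated if and only if $L+H$ is ample, and $H^0(X,L)\ne0$ if and only if $L+H$ is big.
\end{theorem}
\begin{proof}
The inclusion $\Bplus(L+H)\subseteq\Bs|L|$ holds by definition, because $H$ is ample. For the converse fix $x\notin\Bplus(L+H)$, and write $L+H\sim_{\QQ}A+B$ with $A$ ample, $B$ effective and $x\notin\Supp(B)$. Put $P=L-K_X-\frac n2H$, and for $m\ge1$ set
$$N_m=m(L+H)-H,\qquad \Gamma_m=(m-1)B.$$
Then
\begin{equation}\label{step}
N_m-K_X-\Gamma_m-\tfrac n2H\ \sim_{\QQ}\ P+(m-1)A,
\end{equation}
which is admissible. Call $m$ \emph{good} if $N_m\otimes\JJ(\Gamma_m)$ has a section which does not vanish at $x$. Since $N_1=L$ and $\Gamma_1=0$, we must show that $1$ is good.

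Every large $m$ is good. Indeed, (\ref{step}) shows that $N_m-K_X-\Gamma_m-nH$ is ample for $m\gg0$. Then $N_m\otimes\JJ(\Gamma_m)$ is globally generated by (M4), and $\JJ(\Gamma_m)$ is trivial at $x$.

We claim that if $2m$ is good, then so is $m$. Note that $N_{2m}=N_m+(N_m+H)$, and that $\JJ(\Gamma_{2m})\subseteq\JJ(2\Gamma_m)$ because $\Gamma_{2m}=2\Gamma_m+B$. By (\ref{step}), Theorem \ref{subadditivity} applies with
$$(L_1,B_1,t_1)=\big(N_m,\Gamma_m,\tfrac n2\big),\qquad (L_2,B_2,t_2)=\big(N_m+H,\Gamma_m,\tfrac n2+1\big).$$
Use it to expand a section of $N_{2m}\otimes\JJ(\Gamma_{2m})$ which is nonzero at $x$. At least one of the products is nonzero at $x$. So for some integer $j$ both sheaves
$$(N_m+jH)\otimes\JJ(\Gamma_m)\qquad\text{and}\qquad\big(N_m+(1-j)H\big)\otimes\JJ(\Gamma_m)$$
have sections which are nonzero at $x$. One of the integers $j$ and $1-j$ equals $-k$ with $k\ge0$. Multiplying the corresponding section by a section of $kH$ which is nonzero at $x$, we see that $m$ is good, as claimed.

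Descending from a large power of $2$, we conclude that $1$ is good.
\end{proof}

\begin{remark}\label{veronese}
Take $(X,H)=(\PP^n,\OO(2))$ and $L=\OO(-1)$. Then $L-K_X-\frac n2H=0$ and $L+H$ is ample, but $L$ has no sections. So in no dimension can $n/2$ be replaced by a smaller number, and bigness cannot be dropped for secant defective varieties.
\end{remark}

Combined with Mori's cone theorem, the result says that lines are the only obstruction to global generation.

\begin{corollary}\label{lines}
In the setting of Theorem \ref{main}, the following are equivalent:

\noindent
(1) $L$ is globally generated.

\noindent
(2) $L$ is nef.

\noindent
(3) $L\cdot\ell\ge0$ for every line $\ell\subset X$.
\end{corollary}
\begin{proof}
It is enough to show that (3) implies the ampleness of
$$L+H=K_X+\big(\tfrac n2+1\big)H+P,$$
where $P$ is nef. By the cone theorem (\cite{positivity} 1.5.33), $\overline{NE}(X)$ is generated by its part on which $K_X+H$ is nonnegative, together with finitely many rational curves $C$ with $-K_X\cdot C\le n+1$. Clearly $L+H$ is positive on nonzero classes of the first kind. If $H\cdot C\ge2$, then $(L+H)\cdot C\ge-(n+1)+(n+2)>0$. If $H\cdot C=1$, then $C$ is a line and $(L+H)\cdot C>0$ by (3). Now apply Kleiman's criterion.
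\end{proof}

For $L=K_X+aH$ we obtain the statements announced in the Introduction.

\begin{corollary}\label{adjoint}
Let $a$ be an integer. Assume that $a>n/2$, or that $a=n/2$ and $X$ is not secant defective. Then:

\noindent
(1) $K_X+aH$ is globally generated if and only if it is nef, if and only if $X$ contains no line $\ell$ with $-K_X\cdot\ell>a$.

\noindent
(2) $K_X+aH$ has a nonzero section if and only if it is pseudoeffective, if and only if $K_X+(a+1)H$ is big.
\end{corollary}

Thus $K_X+(\lfloor n/2\rfloor+1)H$ is globally generated whenever $K_X$ is nef, and whenever $X$ contains no lines. A nef second adjoint bundle $K_X+(n-2)H$ is globally generated if $n\ge5$, and also if $n=4$ and $X$ is not secant defective. Our method does not decide the case of secant defective fourfolds.

\begin{remark}\label{weighted}
The line bundle in Remark \ref{veronese} is not nef, but a lower bound on $a$ which is linear in $n$ is needed for nef adjoint bundles as well. For $h\ge2$ and $n\ge3$, consider the smooth $n$-fold
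$$X=\Big\{z^h+y^{h+1}+\sum_{i=1}^nx_i^{h(h+1)}=0\Big\}\subset\PP(1,\dots,1,h,h+1),$$
where $y$ and $z$ have weights $h$ and $h+1$. With $A=\OO_X(1)$ we have $K_X=(h^2-h-1-n)A$. The $x_i$ have a single common zero $p\in X$, and $p$ is a base point of $mA$ unless $m$ lies in the semigroup generated by $h$ and $h+1$. The line bundle $H=(h+1)A$ is very ample: its sections embed each open set $\{x_i\neq0\}$, the $x_i^{h+1}$ separate $p$ from all other points, and the $x_iy/z$ are local coordinates at $p$.

For $h=2$ and $n=3a$ we get $K_X+aH=A$, which is ample and has a base point.\footnote{These are del Pezzo manifolds of degree one. For $n=3$ this is the counterexample mentioned in the Introduction, due to Lanteri, Palleschi and Sommese.} The threshold above which nefness implies global generation is therefore asymptotically between $n/3$ and $n/2$; we do not know its exact value. For $h=a+2$ and $n=a(a+3)$ we get $K_X=A$, and $K_X+aH=(ah+a+1)A$ has a base point. So no bound independent of $n$ is possible even when $K_X$ is ample.
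\end{remark}

With half a copy of $H$ more, the same kind of descent separates points and tangent vectors.

\begin{proposition}\label{veryample}
Let $L$ be an ample line bundle on $X$ such that $L-K_X-\frac{n+1}2H$ is admissible. Then $L$ is very ample. In particular, for every integer $a\ge n/2+1$, the bundle $K_X+aH$ is very ample if and only if it is ample.
\end{proposition}
\begin{proof}
Let $N$ be a positive multiple of $L$. It satisfies the same hypotheses as $L$, and is globally generated by Theorem \ref{main}. Suppose that $W\subset X$ is a subscheme of length two such that $H^0(X,N)\to H^0(W,N_{|W})$ is not surjective. The image is then a one-dimensional space $\CC e$, where $e$ generates $N_{|W}$ as an $\OO_W$-module.

Let $s\in H^0(X,N-jH)$ with $j>0$. Since $jH$ is very ample, the restriction of $s\cdot H^0(X,jH)$ to $W$ is an $\OO_W$-submodule of $N_{|W}$. It is contained in $\CC e$, so it must be zero, and hence $s_{|W}=0$. By Theorem \ref{subadditivity},
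$$H^0(X,2N)=\sum_{j\ge0}H^0(X,N+jH)\cdot H^0(X,N-jH).$$
Only the term $j=0$ survives on $W$, so the image of $H^0(X,2N)$ there is $\CC e^2$. Thus if $L$ failed to separate $W$, so would $2^rL$ for every $r$. This is impossible, as $L$ is ample.
\end{proof}

The bound on $a$ is sharp for even $n$. Indeed, let $X\to\PP^n$ be a double cover branched along a smooth quartic, and $A$ the pullback of $\OO(1)$. Then $H=2A$ is very ample, while $K_X+\frac n2H=A$ is ample but not very ample.

\medskip

We turn to consequences of non-vanishing. By analogy with lattice polytopes, define the \emph{codegree} of $(X,H)$ as the least integer $c\ge1$ with $H^0(X,K_X+cH)\ne0$. Let $\mu$ be the least real number such that $K_X+\mu H$ is pseudoeffective. For toric $X$, the following equality is part of the main theorem of \cite{dn}.

\begin{corollary}
If the codegree $c$ of $(X,H)$ is at least $(n+3)/2$, then $c=\mu$.
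\end{corollary}
\begin{proof}
Clearly $\mu\le c$. Since $c-1>n/2$ and $K_X+(c-1)H$ has no sections, Corollary \ref{adjoint}(2) shows that $K_X+cH$ is not big. Hence $\mu\ge c$.
\end{proof}

For the last application we use the optimal form of bend-and-break, due to Jovinelly, Lehmann and Riedl \cite{jlr}: if $C\subset X$ is an irreducible curve with $K_X\cdot C<0$, then through every point of $C$ there is a rational curve $R$ with
\begin{equation}\label{bend}
H\cdot R\le(n+1)\,\frac{H\cdot C}{-K_X\cdot C}.
\end{equation}

\begin{corollary}[Criteria for being covered by lines]
Let $X\subseteq\PP^r$ be a smooth irreducible variety of dimension $n$, with hyperplane class $H$. Each of the following conditions implies that $X$ is covered by lines.

\noindent
(1) $H^0(X,K_X+aH)=0$ for some integer $a>n/2$.

\noindent
(2) For some $1\le d<n/2$, the general $d$-dimensional linear section of $X$ has geometric genus zero.

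\noindent
(3) The ideal sheaf $\II_X$ is $m$-regular for some integer $m\le(n+1)/2$.
\end{corollary}
\begin{proof}
Assume (1). By Corollary \ref{adjoint}(2), $K_X+(a+1)H$ is not big. Choose a rational number $t$ with $(n+1)/2<t<a+1$. Then $K_X+tH$ is not pseudoeffective. By \cite{bdpp}, through a general point of $X$ there is an irreducible curve $C$ with $(K_X+tH)\cdot C<0$. By (\ref{bend}), through the same point there is a rational curve of degree less than $(n+1)/t<2$, that is, a line. The union of the lines in $X$ is closed, so it equals $X$.

Condition (2) implies (1) with $a=n-d$, because a nonzero section of $K_X+(n-d)H$ restricts to a nonzero canonical form on a general $d$-dimensional linear section.

For (3) we may assume $r>n$. Put $a=n+1-m$, so that $a>n/2$. Then $H^n(X,-aH)$ injects into $H^{n+1}(\PP^r,\II_X(m-n-1))$, which is zero. Serre duality gives (1).
\end{proof}

The quadratic Veronese embedding of $\PP^n$ contains no lines, has $H^0(K_X+aH)=0$ for all $a\le n/2$, and has a $(\lceil n/2\rceil+1)$-regular ideal sheaf. So none of the three bounds can be improved.

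\end{document}
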